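\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\HH{\mathcal{H}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\cp}{Cap}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\title[Heat loss through a Robin boundary]{An isoperimetric inequality for the heat lost through a Robin boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A body kept at constant temperature heats the surrounding medium through a Robin boundary condition. We prove that, among bodies of given volume, the ball loses the least heat at every time, and that it has the least Robin capacity. This extends to imperfect contact the isoperimetric inequalities for the Wiener sausage and for the Newtonian capacity. The result holds for all convex transfer laws and for nonlinear diffusions, including the Stefan problem. In dimension at least three it comes with a stability estimate which is uniform in time. In the appendix, we show that the stationary inequality can fail for a concave law.
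\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
Let $K\subset\R^d$, $d\ge2$, be a \emph{body}, that is, the closure of a non-empty bounded open set with Lipschitz boundary. We set $\Omega=\R^d\setminus K$ and we denote by $\nu$ the unit normal to $\partial K$ pointing into $K$. Neither $K$ nor $\Omega$ is assumed to be connected. Given $\beta>0$, let $u$ solve
\begin{equation}\label{e:linear}
\partial_tu=\Delta u\ \text{ in }\ \Omega,\qquad \partial_\nu u=\beta(1-u)\ \text{ on }\ \partial K,\qquad u(\cdot,0)=0.
\end{equation}
Then $\int_\Omega u(x,t)\,dx$ is the heat that $K$, kept at temperature $1$, has lost by time $t$. For the Dirichlet condition $u=1$, which corresponds to $\beta=\infty$, this is the expected volume swept out by a Wiener sausage, and it is known to be minimal for the ball among bodies of given volume (see \cite{ps}). For finite $\beta$ the same question has, to our knowledge, remained open, even in the stationary regime (see Section \ref{sub:history}).
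\medskip

We answer it for the more general problem
\begin{equation}\label{e:pb}
\partial_te=\Delta u,\quad u=\varphi(e)\ \text{ in }\ \Omega,\qquad \partial_\nu u=g(1-u)\ \text{ on }\ \partial K,\qquad e(\cdot,0)=0,
\end{equation}
under the following standing assumptions:
\begin{itemize}
\item $\varphi:[0,1]\to[0,1]$ is Lipschitz and non-decreasing, with $\varphi(0)=0$ and $\varphi(1)=1$;
\item $g:[0,\infty)\to[0,\infty)$ is convex and strictly increasing, with $g(0)=0$.
\end{itemize}
Besides \eqref{e:linear}, this covers the porous medium equation, where $\varphi(e)=e^m$ with $m>1$, and the one-phase Stefan problem, where $\varphi(e)=(e-\ell)_+/(1-\ell)$ with $0<\ell<1$. By \emph{the solution} of \eqref{e:pb} we mean the semigroup solution, recalled in Section \ref{s:discrete}; when $\varphi(e)=e$ it is the usual weak solution. We define the heat loss as
$$Q_g(K,t)=\int_\Omega e(x,t)\,dx.$$
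From now on, $B$ is the closed ball centered at the origin with $|B|=|K|$, and $R$ is its radius. We measure the distance of $K$ from a ball by
$$\Lambda(K)=\frac{\inf\big\{\Per(E)\,:\,K\subset E,\ |E|<\infty\big\}}{\Per(B)}\qquad\text{and}\qquad \mathcal A(K)=\min_{x\in\R^d}\frac{|K\triangle(x+B)|}{|K|}.$$
The isoperimetric inequality gives $\Lambda(K)\ge1$. We prove the following theorem.

\begin{teo}[The ball loses the least heat]\label{t:main}
Let $K$, $B$, $\varphi$ and $g$ be as above, and let $t>0$.
\begin{enumerate}[\rm (i)]
\item For every $0<\lambda\le\Lambda(K)$ we have $Q_g(K,t)\ge Q_{\lambda g}(B,t)$. In particular,
\begin{equation}\label{e:main}
Q_g(K,t)\ge Q_g(B,t).
\end{equation}
\item Equality holds in \eqref{e:main} only if $K$ is a ball.
\item Suppose that $d\ge3$. Let $L$ be the Lipschitz constant of $g$ on $[0,1]$, and let $\kappa=\frac{LR}{d-2}$. Then, for a dimensional constant $c_d>0$,
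$$\frac{Q_g(K,t)}{Q_g(B,t)}\ \ge\ 1+\frac{\Lambda(K)-1}{1+\kappa\Lambda(K)}\ \ge\ 1+\frac{c_d}{1+\kappa}\,\mathcal A(K)^2.$$
\end{enumerate}
\end{teo}

\begin{oss}
The range of $\lambda$ in (i) is optimal when $K$ is convex and $\varphi(e)=e$. Indeed, in this case $\Lambda(K)=\Per(K)/\Per(B)$, and $Q_g(K,t)/t\to g(1)\Per(K)$ as $t\to0$.
\end{oss}

We also treat stationary states, for which we allow absorption in the medium. Let $h:[0,1]\to[0,\infty)$ be continuous and non-decreasing, with $h(0)=0$. A \emph{stationary state for $(K,g)$} is a function $u:\Omega\to[0,1]$, of class $H^1$ on bounded open subsets of $\Omega$, which is a weak solution of
\begin{equation}\label{e:stationary}
\Delta u=h(u)\ \text{ in }\ \Omega,\qquad \partial_\nu u=g(1-u)\ \text{ on }\ \partial K,\qquad \lim_{|x|\to\infty}u(x)=0.
\end{equation}
When $d\ge3$, $h=0$ and $g(s)=\beta s$, the flux $\int_{\partial K}g(1-u)\,d\HH^{d-1}$ is the Robin capacity
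$$\cp_\beta(K)=\min\Big\{\int_\Omega|\nabla u|^2\,dx+\beta\int_{\partial K}(1-u)^2\,d\HH^{d-1}\ :\ u\in L^{\frac{2d}{d-2}}(\Omega),\ \nabla u\in L^2(\Omega)\Big\}.$$
We write $\cp(K)$ for the Newtonian capacity, so that $\cp(B)=(d-2)\Per(B)/R$.

\begin{teo}[The ball has the least stationary flux]\label{t:stationary}
Let $0<\lambda\le\Lambda(K)$. If $u$ is a stationary state for $(K,g)$ and $\bar u$ is a radial stationary state for $(B,\lambda g)$, then
$$\int_{\partial K}g(1-u)\,d\HH^{d-1}\ge\int_{\partial B}\lambda g(1-\bar u)\,d\HH^{d-1}.$$
In particular, for $d\ge3$ and every $\beta>0$,
\begin{equation}\label{e:capacity}
\frac1{\cp_\beta(K)}\le\frac1{\beta\Lambda(K)\Per(B)}+\frac1{\cp(B)}\le\frac1{\cp_\beta(B)},
\end{equation}
and balls are the only minimizers of $\cp_\beta$ among bodies of given volume.
\end{teo}

\subsection{Strategy of the proof and plan of the paper}
Both theorems rest on a pointwise bound for the rearrangement of a subharmonic function satisfying the boundary condition in \eqref{e:pb}. Section \ref{s:prelim} collects the facts on perimeters and rearrangements that we need. In Appendix \ref{s:example} we show that the convexity of $g$ cannot be dropped from Theorem \ref{t:stationary}.

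\subsubsection{Reduction to elliptic problems}
In Section \ref{s:discrete} we discretize \eqref{e:pb} in time. Since the medium is initially cold, the discrete solutions increase from one step to the next. Thus the temperature is subharmonic at each step.

\subsubsection{The pointwise estimate}
Let $I(y)$ be the perimeter of the ball of volume $|K|+y$, and let $P=\lambda\Per(B)$. In Proposition \ref{p:pointwise} we prove that the decreasing rearrangement $u^*$ satisfies
\begin{equation}\label{e:pointwise_intro}
1-u^*(y)\le g^{-1}\Big(\frac FP\Big)+\int_0^y\frac{\Phi(z)}{I(z)^2}\,dz.
\end{equation}
Here $F$ is the total flux through $\partial K$, and $\Phi(z)$ bounds the part of this flux which is not absorbed in the superlevel set of measure $z$. For the ball with the law $\lambda g$, \eqref{e:pointwise_intro} is an identity.

\subsubsection{Comparison with the ball}
Since \eqref{e:pointwise_intro} cannot be differentiated in $y$, it does not give the usual comparison of concentrations. In Section \ref{s:ball} we compare instead two potentials, which are obtained from the concentrations by one more integration. Their order is preserved by the time steps, and at $y=0$ it gives Theorem \ref{t:main} (i). Claims (ii) and (iii) then reduce to a comparison of two radial solutions.

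\subsection{On the pointwise estimate}
We argue on the level sets of $v=1-u$, as in Talenti's method \cite{talenti}. Level sets which reach a Robin boundary were handled by Bossel \cite{bossel}, Daners \cite{daners}, and Alvino, Nitsch and Trombetti \cite{ant}. Following Caffarelli and Kriventsov \cite{ck}, Guarino Lo Bianco, La Manna and Velichkov \cite{glv} obtained lower bounds in a Robin free boundary problem by adding a sublevel set to the optimal set, and then applying the coarea formula and the Cauchy-Schwarz and isoperimetric inequalities. We apply the same three tools to the sets $K\cup\{v<s\}$.

On a single level, these tools lose a factor of two. To see this, take $g(s)=\beta s$, let $m(s)=|\{v<s\}|$, and let $p_i$ and $p_e$ be the areas of the parts of $\partial(K\cup\{v<s\})$ lying in $\Omega$ and on $\partial K$. One finds
$$\Phi\ge \frac{p_i^2}{m'}+\beta s\,p_e\qquad\text{and}\qquad p_i+p_e\ge I.$$
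These imply the radial inequality $\Phi m'\ge I^2$, for all values of $p_e$, only if $\Phi\le\frac12\beta sI$, whereas $\Phi=\beta sI$ on the boundary of the ball. We show that, above a suitable level $s_0$, the relative error in the radial inequality is at most $p_e/P$. The sum of these errors is the boundary integral $\frac1P\int_{\partial K}(v-s_0)_+$. By Jensen's inequality, the first term in \eqref{e:pointwise_intro} pays both for this integral and for all the levels below $s_0$.

Symmetrization for parabolic equations goes back to Bandle \cite{bandle}, and its combination with the implicit scheme to V\'azquez \cite{vazquez}. Potentials of solutions of nonlinear diffusion equations were used by Pierre \cite{pierre} to prove uniqueness.

\subsection{Dirichlet and Robin conditions in exterior domains}\label{sub:history}
The inequality $\cp(K)\ge\cp(B)$ was stated by Poincar\'e and proved by Szeg\H o \cite{szego}. Spitzer \cite{spitzer} studied the heat loss for $\beta=\infty$ and related it to the capacity and to Brownian motion. The optimality of the ball at every time is contained in the Wiener sausage inequality of Peres and Sousi \cite{ps}. Isoperimetric inequalities for the Stefan problem with prescribed temperature were obtained by Gustafsson and Mossino \cite{gm}. In all these cases $\partial K$ is a level set of the solution, which is no longer true for finite $\beta$.

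For the Robin condition, the inequalities in \cite{bossel,daners,bg,ant} concern the region enclosed by the Robin boundary. The closest result to ours is the optimality of concentric balls in the insulation problem of Bucur, Nahon, Nitsch and Trombetti \cite{bnnt}. That problem is stationary, and the Robin condition is imposed on the outer surface of a bounded layer. In exterior domains, Krej\v ci\v r\'ik and Lotoreichik \cite{kl} studied the lowest eigenvalue with a negative Robin parameter. Enclosures of least perimeter, which appear in $\Lambda(K)$, were recently used for the interior eigenvalue with negative parameter by Zhao \cite{zhao}.

Problem \eqref{e:linear} is also the model of Collins and Kimball \cite{collins} for particles which diffuse towards a partially reactive target. The heat loss is then the amount of particles that have reacted. For a ball, their formula states that the surface resistance and the diffusion resistance add up. For a general body, testing $\cp_\beta(K)$ with multiples of the capacitary potential gives
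$$\frac1{\cp_\beta(K)}\ge\frac1{\beta\Per(K)}+\frac1{\cp(K)}.$$
For convex bodies, \eqref{e:capacity} says that this inequality is reversed when $\cp(K)$ is replaced by $\cp(B)$.

\section{Preliminaries}\label{s:prelim}
\subsection{Perimeter of sets containing $K$}
With $\omega_d$ the volume of the unit ball, we have
$$I(y)=d\,\omega_d^{1/d}\big(|K|+y\big)^{\frac{d-1}d}\qquad\text{for}\quad y\ge0.$$
In particular $I\ge I(0)=\Per(B)$, and
\begin{equation}\label{e:resistance}
\int_0^\infty\frac{dy}{I(y)^2}=\frac{R}{(d-2)\Per(B)}\qquad\text{if}\quad d\ge3.
\end{equation}
Let $0<P\le\Lambda(K)\Per(B)$. By the definition of $\Lambda(K)$ and the isoperimetric inequality,
\begin{equation}\label{e:isop}
\Per(K\cup U)\ge\max\big\{P,\,I(|U|)\big\}\quad\text{for every}\quad U\subset\Omega\quad\text{with}\quad |U|<\infty.
\end{equation}

\begin{lemma}[$\Lambda$ controls the asymmetry]\label{l:asymmetry}
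There is a dimensional constant $c_d>0$ such that $1-\Lambda(K)^{-1}\ge c_d\,\mathcal A(K)^2$. In particular, $\Lambda(K)=1$ only if $K$ is a ball.
\end{lemma}
\begin{proof}
Since $\mathcal A(K)\le2$, we may suppose that $\Lambda(K)<2$. Given $\mu\in(\Lambda(K),2)$, we choose a set $E\supset K$ of finite measure with $\Per(E)\le\mu\Per(B)$. The isoperimetric inequality gives $|E\setminus K|\le C_d(\mu-1)|K|$. By the quantitative isoperimetric inequality \cite{fmp}, there is a ball $B'$ with $|B'|=|E|$ and
$$\frac{|E\triangle B'|^2}{|E|^2}\le C_d\Big(\frac{\Per(E)}{\Per(B')}-1\Big)\le C_d(\mu-1).$$
Comparing $K$ with the ball of volume $|K|$ concentric with $B'$, we get $\mathcal A(K)\le C_d\sqrt{\mu-1}$. We conclude by letting $\mu\to\Lambda(K)$.
\end{proof}

\subsection{Rearrangements and radial functions}\label{sub:rearr}
Let $f:\Omega\to[0,1]$ be measurable, with $|\{f>\sigma\}|<\infty$ for every $\sigma>0$. Its decreasing rearrangement is
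$$f^*(y)=\inf\big\{\sigma>0\ :\ |\{f>\sigma\}|\le y\big\},\qquad y\ge0.$$
It tends to zero at infinity, it is monotone in $f$, and $(\varphi(f))^*=\varphi(f^*)$. If $f\in L^1(\Omega)$ and $U\subset\Omega$ has finite measure, then the Hardy-Littlewood inequality reads
\begin{equation}\label{e:hl}
\int_{\Omega\setminus U}f\,dx\ge\int_{|U|}^\infty f^*(y)\,dy,
\end{equation}
with equality when $U$ is a superlevel set of $f$.

Radial functions on $\R^d\setminus B$ carry a bar, and we regard them as functions of the volume variable $y=\omega_d|x|^d-|B|$. In this variable, the Lebesgue measure is $dy$, the radial derivative is $I\bar u'$, and the Laplacian is $(I^2\bar u')'$.

\section{A family of time-discrete problems}\label{s:discrete}
Let $\mathcal C=\{e\in L^1(\Omega):0\le e\le1\}$. Given $\tau>0$ and $f\in L^1(\Omega)\cap L^\infty(\Omega)$, we look for $e\in\mathcal C$ such that $u=\varphi(e)\in H^1(\Omega)$ and
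\begin{equation}\label{e:step}
\int_\Omega\frac{e-f}\tau\,\xi\,dx+\int_\Omega\nabla u\cdot\nabla\xi\,dx=\int_{\partial K}g(1-u)\,\xi\,d\HH^{d-1}\quad\text{for every}\quad\xi\in H^1(\Omega).
\end{equation}
The next lemma is standard; we include its proof since $\Omega$ is unbounded and $\varphi$ may be degenerate.

\begin{lemma}[One time step]\label{l:step}
The problem \eqref{e:step} has the following properties.
\begin{enumerate}[\rm (i)]
\item If $f\in\mathcal C$, then there is a unique solution.
\item If $e$ and $\hat e$ are solutions with data $(f,g)$ and $(\hat f,\hat g)$, where $g\le\hat g$, then
$$\int_\Omega(e-\hat e)_+\,dx\le\int_\Omega(f-\hat f)_+\,dx.$$
\item Every solution satisfies $\int_\Omega(e-f)\,dx=\tau\int_{\partial K}g(1-u)\,d\HH^{d-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
To prove (ii), we test the difference of the two equations with $\min\{(u-\hat u)_+/\sigma,1\}$. The gradient term is non-negative and the boundary term is non-positive. Letting $\sigma\to0$, we obtain
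$$\int_{\{u>\hat u\}}(e-\hat e)\,dx\le\int_{\{u>\hat u\}}(f-\hat f)\,dx.$$
We have $e>\hat e$ on $\{u>\hat u\}$ and $e<\hat e$ on $\{u<\hat u\}$. Moreover $u,\hat u\in H^2_{loc}(\Omega)$, so almost everywhere on $\{u=\hat u\}$ we have $\Delta u=\Delta\hat u$, that is, $e-\hat e=f-\hat f$. This gives (ii), and hence uniqueness.

For (iii), we take $\xi(x)=\chi(x/\rho)$, where $\chi\in C^\infty_c(\R^d)$ equals $1$ near the origin. For large $\rho$ the gradient term is $-\int_\Omega u\Delta\xi\,dx$. It tends to zero as $\rho\to\infty$, because $0\le u\le\Lip(\varphi)\,e$ is integrable.

It remains to prove existence. Suppose first that $\varphi$ is bi-Lipschitz. We extend $\varphi^{-1}$ by the identity outside $[0,1]$, and we let $\Psi$ be its primitive with $\Psi(0)=0$. We also set $\Gamma(s)=\int_0^sg(\min\{r_+,1\})\,dr$. The functional
$$u\mapsto\int_\Omega\Big(\frac\tau2|\nabla u|^2+\Psi(u)-fu\Big)dx+\tau\int_{\partial K}\Gamma(1-u)\,d\HH^{d-1}$$
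is convex, continuous and coercive on $H^1(\Omega)$, so it has a minimizer $u$. Testing the Euler-Lagrange equation with $\min\{u,0\}$ and with $(u-1)_+$, we get $0\le u\le1$. Thus \eqref{e:step} holds with $e=\varphi^{-1}(u)$. Testing with $\min\{u/\sigma,1\}$, where $\sigma\to0$, and with $u$, we find
\begin{equation}\label{e:apriori}
\max\Big\{\int_\Omega e\,dx,\ \tau\int_\Omega|\nabla u|^2\,dx\Big\}\le\int_\Omega f\,dx+\tau g(1)\Per(K).
\end{equation}
In the general case, let $e_\eps$ and $u_\eps$ correspond to $\varphi_\eps(e)=(1-\eps)\varphi(e)+\eps e$. By \eqref{e:apriori}, along a subsequence, $e_\eps$ converges weakly in $L^2(\Omega)$ to some $e\in\mathcal C$, and $u_\eps$ converges to some $u$ weakly in $H^1(\Omega)$ and strongly in $L^2_{loc}(\Omega)$ and in $L^2(\partial K)$. Hence \eqref{e:step} passes to the limit. So does the inequality $(u_\eps-\varphi_\eps(c))(e_\eps-c)\ge0$, for each $c\in[0,1]$. Therefore, almost everywhere, $(u-\varphi(c))(e-c)\ge0$ for all rational $c\in[0,1]$. Since $0\le u\le1$, this forces $u=\varphi(e)$.
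\end{proof}

Given $t>0$ and $N\ge1$, we set $\tau=t/N$ and $e_0=0$. For $k\ge1$, we let $e_k$ be the solution of \eqref{e:step} with $f=e_{k-1}$, and we write $u_k=\varphi(e_k)$. Lemma \ref{l:step} and induction give
\begin{equation}\label{e:monotone}
0=e_0\le e_1\le e_2\le\dots\qquad\text{and}\qquad\int_\Omega e_k\,dx\le k\tau g(1)\Per(K).
\end{equation}
We recall the theorem of Crandall and Liggett \cite{cl}: if $\mathcal L$ is an accretive operator in a Banach space and the range of $\mathrm{Id}+\tau\mathcal L$ contains the closure of the domain of $\mathcal L$ for every $\tau>0$, then $(\mathrm{Id}+\frac tN\mathcal L)^{-N}x$ converges as $N\to\infty$ for every $x$ in this closure. By Lemma \ref{l:step}, this applies in $L^1(\Omega)$ to $\mathcal Le=-\Delta\varphi(e)$, defined on those $e\in\mathcal C$ that solve \eqref{e:step} for some $f$. The bound on $e_1$ in \eqref{e:monotone} shows that $0$ is in the closure of the domain. The \emph{semigroup solution} of \eqref{e:pb} is the $L^1$ limit $e(\cdot,t)=\lim_Ne_N$. In particular,
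\begin{equation}\label{e:limit}
Q_g(K,t)=\lim_{N\to\infty}\int_\Omega e_N\,dx.
\end{equation}
When $\varphi(e)=e$, \eqref{e:step} is the implicit Euler scheme for the $L^2$ gradient flow of a convex functional, and its limit is the unique weak solution of \eqref{e:pb}.

\begin{lemma}[The scheme for the ball]\label{l:radial}
Let $\lambda>0$ and $P=\lambda\Per(B)$. Let $\bar e_k$ and $\bar u_k$ be the discrete solutions for the ball $B$ and the law $\lambda g$. These functions are radial. Setting
$$\bar T_k(y)=\int_y^\infty\bar e_k(z)\,dz\qquad\text{and}\qquad\bar F_k=Pg\big(1-\bar u_k(0)\big),$$
we have, for $k\ge1$, that $\tau\bar F_k=\bar T_k(0)-\bar T_{k-1}(0)$ and
\begin{equation}\label{e:radial}
1-\bar u_k(y)=g^{-1}\Big(\frac{\bar F_k}P\Big)+\frac1\tau\int_0^y\frac{\bar T_k-\bar T_{k-1}}{I^2}\,dz\quad\text{for every}\quad y\ge0.
\end{equation}
Moreover, $\bar F_1\ge\bar F_2\ge\dots$, and all these numbers are strictly positive.
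\end{lemma}
\begin{proof}
The symmetry follows from uniqueness, and the formula for $\tau\bar F_k$ is Lemma \ref{l:step} (iii). In the volume variable, \eqref{e:step} becomes
$$\tau(I^2\bar u_k')'=\bar e_k-\bar e_{k-1},\qquad -I(0)^2\bar u_k'(0)=\bar F_k.$$
Thus $-\tau I^2\bar u_k'=\bar T_k-\bar T_{k-1}$, which gives \eqref{e:radial}. The sequence $\bar F_k$ is non-increasing by \eqref{e:monotone}. If $\bar F_k=0$, then $\bar e_k$ and $\bar e_{k-1}$ have the same integral, so they coincide. Then \eqref{e:radial} gives $\bar u_k\equiv1$, which is not in $L^2$.
\end{proof}

\section{A pointwise estimate for the rearrangement}\label{s:pointwise}
In this section we prove \eqref{e:pointwise_intro}, in a form that applies to both \eqref{e:step} and \eqref{e:stationary}.

\begin{prop}[Pointwise estimate]\label{p:pointwise}
Let $0<P\le\Lambda(K)\Per(B)$. Let $u:\Omega\to[0,1]$ be of class $H^1$ on bounded open subsets of $\Omega$, and set
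$$F=\int_{\partial K}g(1-u)\,d\HH^{d-1}.$$
Let $j\in L^\infty(\Omega)$ and $\Phi\in C([0,\infty))$ be non-negative. Suppose that, for every $\sigma\in(0,1)$:
\begin{enumerate}[\quad\rm(a)]
\item the set $\{u>\sigma\}$ has finite measure and $(u-\sigma)_+\in H^1(\Omega)$;
\item $\displaystyle\int_{\{u>\sigma\}}|\nabla u|^2\,dx+\int_\Omega j\,(u-\sigma)_+\,dx=\int_{\partial K}g(1-u)(u-\sigma)_+\,d\HH^{d-1}$;
\item $\displaystyle F-\int_{\{u>\sigma\}}j\,dx\le\Phi\big(|\{u>\sigma\}|\big)$.
\end{enumerate}
Then
\begin{equation}\label{e:pointwise}
1-u^*(y)\le g^{-1}\Big(\frac FP\Big)+\int_0^y\frac{\Phi(z)}{I(z)^2}\,dz\quad\text{for every}\quad y\ge0.
\end{equation}
\end{prop}
\begin{proof}
Let $v=1-u$. For $s\in(0,1)$ we define
\begin{align*}
m(s)&=|\{v<s\}|,& p_i(s)&=\Per\big(\{v<s\};\Omega\big),\\
D(s)&=\frac{d}{ds}\int_{\{v<s\}}|\nabla v|^2\,dx,& p_e(s)&=\HH^{d-1}\big(\partial K\cap\{v>s\}\big).
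\end{align*}
By monotonicity, $m'(s)$ and $D(s)$ exist, and are finite and non-negative, for almost every $s$.
\medskip

\noindent{\bf Step 1. \it Three relations on almost every level.}
We write (b) with $\sigma=1-s$ and we differentiate in $s$. For almost every $s$ this gives
$$D(s)+\int_{\{v<s\}}j\,dx=\int_{\partial K\cap\{v\le s\}}g(v)\,d\HH^{d-1}.$$
We add the integral of $g(v)$ over $\partial K\cap\{v>s\}$ to both sides. Using $j\ge0$ and (c), we obtain
\begin{equation}\label{e:flux}
D(s)+g(s)p_e(s)+\int_{\partial K}\big(g(v)-g(s)\big)_+\,d\HH^{d-1}\le\min\big\{F,\ \Phi(m(s))\big\}.
\end{equation}
Next, the coarea formula and the Cauchy-Schwarz inequality yield
$$\Big(\int_s^{s+\eps}p_i(r)\,dr\Big)^2\le\big(m(s+\eps)-m(s)\big)\int_{\{s\le v<s+\eps\}}|\nabla v|^2\,dx.$$
Dividing by $\eps^2$ and letting $\eps\to0$, we find for almost every $s$
\begin{equation}\label{e:cs}
p_i(s)^2\le D(s)\,m'(s).
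\end{equation}
Finally, for almost every $s$, the trace on $\partial K$ of the characteristic function of $\{v\ge s\}$ is the characteristic function of $\partial K\cap\{v>s\}$. The perimeter of $K\cup\{v<s\}$ is then $p_i(s)+p_e(s)$ (see \cite[Chapter 3]{afp}), and \eqref{e:isop} gives
\begin{equation}\label{e:perimeter}
p_i(s)+p_e(s)\ge A(s):=\max\big\{P,\ I(m(s))\big\}.
\end{equation}

\noindent{\bf Step 2. \it The threshold level.}
The function
$$G(s)=Pg(s)+\int_{\partial K}\big(g(v)-g(s)\big)_+\,d\HH^{d-1}$$
is continuous on $[0,1]$, and $G(0)=F$. So we can define
$$s_0=\max\big\{s\in[0,1]\ :\ G(s)\le F\big\}.$$
For $s>s_0$ we have $F<G(s)$. Thus \eqref{e:flux} implies that
\begin{equation}\label{e:above}
0\le D(s)<g(s)\big(P-p_e(s)\big)\quad\text{for almost every}\quad s\in(s_0,1).
\end{equation}
Letting $s$ decrease to $s_0$, we see that $\Sigma=\partial K\cap\{v>s_0\}$ satisfies $\HH^{d-1}(\Sigma)\le P$. This also holds if $s_0=1$, as $\Sigma$ is then empty. We apply Jensen's inequality to the values of $v$ on $\Sigma$, weighted by $P^{-1}\HH^{d-1}$, together with the value $s_0$, weighted by $1-P^{-1}\HH^{d-1}(\Sigma)$. We get
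$$g\Big(s_0+\frac1P\int_{\partial K}(v-s_0)_+\,d\HH^{d-1}\Big)\le\frac{G(s_0)}P\le\frac FP,$$
which we rewrite as
\begin{equation}\label{e:jensen}
s_0+\frac1P\int_{s_0}^1p_e(s)\,ds\le g^{-1}\Big(\frac FP\Big).
\end{equation}

\noindent{\bf Step 3. \it The levels above the threshold.}
Fix $s\in(s_0,1)$ at which \eqref{e:flux}--\eqref{e:above} hold, and set $q=A-p_e$. By \eqref{e:perimeter} and \eqref{e:above}, we have $0<q\le p_i$ and $g(s)\ge D/q$. Hence \eqref{e:flux} gives
$$\Phi(m)\ge D+g(s)p_e\ge D\Big(1+\frac{p_e}q\Big)=\frac{DA}q.$$
We multiply by $m'$ and use that $Dm'\ge q^2$, by \eqref{e:cs}. It follows that $\Phi(m)m'\ge Aq$, and so
\begin{equation}\label{e:error}
\frac{\Phi(m)\,m'}{I(m)^2}\ge\frac{\Phi(m)\,m'}{A^2}\ge1-\frac{p_e}A\ge1-\frac{p_e}P.
\end{equation}

\noindent{\bf Step 4. \it Conclusion.}
The function $s\mapsto\int_0^{m(s)}\Phi I^{-2}\,dz$ is non-negative and non-decreasing. Its derivative is, almost everywhere, the left-hand side of \eqref{e:error}. Therefore, for $s\in(s_0,1)$,
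$$\int_0^{m(s)}\frac{\Phi}{I^2}\,dz\ge s-s_0-\frac1P\int_{s_0}^1p_e(r)\,dr.$$
Together with \eqref{e:jensen}, this gives
$$s\le g^{-1}\Big(\frac FP\Big)+\int_0^{m(s)}\frac{\Phi}{I^2}\,dz,$$
and for $s\le s_0$ the same inequality follows from \eqref{e:jensen} alone. If $0<s<1-u^*(y)$, then $m(s)=|\{u>1-s\}|\le y$. Taking the supremum over such $s$, we obtain \eqref{e:pointwise}.
\end{proof}

\section{Optimality of the ball}\label{s:ball}
\subsection{Comparison of the potentials}
We fix $0<\lambda\le\Lambda(K)$ and we set $P=\lambda\Per(B)$. Let $e_k$ and $u_k$ be the discrete solutions for $(K,g)$, and let $\bar e_k$, $\bar u_k$, $\bar T_k$ and $\bar F_k$ be as in Lemma \ref{l:radial}. We define
$$T_k(y)=\int_y^\infty e_k^*(z)\,dz,\qquad F_k=\int_{\partial K}g(1-u_k)\,d\HH^{d-1},\qquad\eta_k=T_k-\bar T_k.$$
For $k\ge1$, let $\gamma_k$ be the right derivative of the concave, strictly increasing function $F\mapsto g^{-1}(F/P)$ at the point $\bar F_k>0$. We also set $\gamma_0=\gamma_1$. Since the sequence $\bar F_k$ is non-increasing,
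\begin{equation}\label{e:gamma}
0<\gamma_{k-1}\le\gamma_k<\infty\qquad\text{and}\qquad g^{-1}\Big(\frac{F_k}P\Big)-g^{-1}\Big(\frac{\bar F_k}P\Big)\le\gamma_k(F_k-\bar F_k).
\end{equation}

\begin{lemma}[The potentials stay ordered]\label{l:comparison}
For every $k\ge0$ and every $y\ge0$,
$$Z_k(y):=\gamma_k\,\eta_k(0)+\int_0^y\frac{\eta_k(z)}{I(z)^2}\,dz\ge0.$$
\end{lemma}
\begin{proof}
We have $Z_0=0$. Let $k\ge1$ and suppose that $Z_{k-1}\ge0$. In particular, $\eta_{k-1}(0)\ge0$.
\medskip

\noindent{\bf Step 1. \it An inequality for $Z_k$.}
We apply Proposition \ref{p:pointwise} to $u_k$, with
$$j=\frac{e_k-e_{k-1}}\tau\qquad\text{and}\qquad\Phi=\frac{T_k-T_{k-1}}\tau.$$
Both functions are non-negative by \eqref{e:monotone}. Conditions (a) and (b) follow from $u_k\in H^1(\Omega)$ and \eqref{e:step}. To check (c), we observe that $U=\{u_k>\sigma\}$ is a superlevel set of $e_k$. Thus Lemma \ref{l:step} (iii) and \eqref{e:hl} give
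$$\tau F_k-\int_U(e_k-e_{k-1})\,dx=\int_{\Omega\setminus U}(e_k-e_{k-1})\,dx\le T_k(|U|)-T_{k-1}(|U|).$$
We now subtract \eqref{e:radial} from \eqref{e:pointwise}. Using \eqref{e:gamma} and the identity $\tau(F_k-\bar F_k)=\eta_k(0)-\eta_{k-1}(0)$, we get
\begin{align*}
\tau\big(\bar u_k(y)-u_k^*(y)\big)&\le\gamma_k\big(\eta_k(0)-\eta_{k-1}(0)\big)+\int_0^y\frac{\eta_k-\eta_{k-1}}{I^2}\,dz\\
&=Z_k(y)-Z_{k-1}(y)-(\gamma_k-\gamma_{k-1})\,\eta_{k-1}(0)\ \le\ Z_k(y).
\end{align*}

\noindent{\bf Step 2. \it A minimum principle.}
Suppose that the set $\{Z_k<0\}\subset[0,\infty)$ has a connected component $J$. By Step 1, we have $\varphi(\bar e_k)<\varphi(e_k^*)$ almost everywhere in $J$. Hence $\eta_k'=\bar e_k-e_k^*<0$ almost everywhere in $J$, and the Lipschitz function $\eta_k$ is decreasing on $J$.

There is a point $y_0\in J$ with $\eta_k(y_0)<0$. Indeed, if $0\in J$ we can take $y_0=0$. Otherwise $Z_k$ vanishes at the left endpoint of $J$, so $Z_k'=\eta_k/I^2$ is negative somewhere in $J$. Consequently, on $J\cap[y_0,\infty)$ we have $\eta_k\le\eta_k(y_0)<0$, and $Z_k$ is decreasing there. Thus $J$ is unbounded, and we reach a contradiction with the fact that $\eta_k(y)\to0$ as $y\to\infty$.
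\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (i)]
At $y=0$, Lemma \ref{l:comparison} gives $T_N(0)\ge\bar T_N(0)$. The claim follows from \eqref{e:limit} as $N\to\infty$.
\end{proof}

\subsection{The equality case and stability}
It remains to estimate how much the heat loss of the ball grows when $g$ is replaced by $\lambda g$.

\begin{lemma}[Dependence on the transfer law]\label{l:lambda}
Let $\lambda\ge1$, $Q=Q_g(B,t)$ and $\delta=Q_{\lambda g}(B,t)-Q$. Then $Q>0$, and $\delta>0$ if $\lambda>1$. If $d\ge3$, then
$$\delta\ge\frac{\lambda-1}{1+\kappa\lambda}\,Q.$$
\end{lemma}
\begin{proof}
We mark with a bar the radial discrete solutions for the law $\lambda g$, and with a hat those for the law $g$. We set $Q_N=\hat T_N(0)$ and $\delta_N=\bar T_N(0)-\hat T_N(0)$, so that $Q_N\to Q$ and $\delta_N\to\delta$. All sums below run over $1\le k\le N$.

We sum \eqref{e:radial} for the law $g$ over $k$, and we integrate over $y\in(0,1)$. Using the concavity of $g^{-1}$, we obtain
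$$t\big(1-\Lip(\varphi)\,Q_N\big)\le\int_0^1\sum_k\tau(1-\hat u_k)\,dy\le t\,g^{-1}\Big(\frac{Q_N}{t\Per(B)}\Big)+\frac{Q_N}{\Per(B)^2}.$$
This rules out $Q_N\to0$, so $Q>0$.

By Lemma \ref{l:step} (ii), we have $\hat e_k\le\bar e_k$. Hence $\hat u_k\le\bar u_k$ and $0\le\bar T_N-\hat T_N\le\delta_N$. Consider
$$W=\sum_k\tau(\bar u_k-\hat u_k)\ge0.$$
By \eqref{e:monotone}, $\int_0^\infty W\,dy\le C$, with $C$ independent of $N$. By \eqref{e:radial}, $W'=-(\bar T_N-\hat T_N)/I^2$. Thus, for every $y>0$,
$$W(0)\le\frac Cy+\delta_N\int_0^y\frac{dz}{I^2}.$$
On the other hand,
$$\delta_N=\Per(B)\sum_k\tau\Big(\lambda g\big(1-\bar u_k(0)\big)-g\big(1-\hat u_k(0)\big)\Big)\ge(\lambda-1)Q_N-\lambda L\Per(B)\,W(0).$$
Combining the last two inequalities and letting $N\to\infty$, we find
$$(\lambda-1)Q\le\delta+\lambda L\Per(B)\Big(\frac Cy+\delta\int_0^y\frac{dz}{I^2}\Big)\quad\text{for every}\quad y>0.$$
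We now let $y\to\infty$. If $\delta=0$, we get $\lambda=1$. If $d\ge3$, then \eqref{e:resistance} gives $(\lambda-1)Q\le(1+\kappa\lambda)\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (ii) and (iii)]
We apply Theorem \ref{t:main} (i) and Lemma \ref{l:lambda} with $\lambda=\Lambda(K)$. Equality in \eqref{e:main} forces $\Lambda(K)=1$, and then $K$ is a ball by Lemma \ref{l:asymmetry}. For $d\ge3$ we obtain the first inequality in (iii). The second one follows from Lemma \ref{l:asymmetry}, since $1+\kappa\lambda\le\lambda(1+\kappa)$.
\end{proof}

\subsection{Stationary states}
\begin{proof}[Proof of Theorem \ref{t:stationary}]
Let $P=\lambda\Per(B)$, and let $F$ and $\bar F$ be the fluxes of $u$ and $\bar u$. We set
$$\Phi(y)=\Big(F-\int_0^yh(u^*)\,dz\Big)_+\qquad\text{and}\qquad\bar\Phi(y)=\bar F-\int_0^yh(\bar u)\,dz.$$
The radial equation gives $-I^2\bar u'=\bar\Phi$ and $1-\bar u(0)=g^{-1}(\bar F/P)$. The function $\bar\Phi$ is non-increasing. It is also non-negative, for otherwise $\bar u\ge0$ would be strictly increasing near infinity and could not tend to zero.

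Since $(u-\sigma)_+$ has bounded support, Proposition \ref{p:pointwise} applies with $j=h(u)$ and this $\Phi$. It yields
$$u^*(y)-\bar u(y)\ge\psi(y):=g^{-1}\Big(\frac{\bar F}P\Big)-g^{-1}\Big(\frac FP\Big)+\int_0^y\frac{\bar\Phi-\Phi}{I^2}\,dz.$$
Suppose that $F<\bar F$, so that $\psi(0)>0$. On any interval $[0,y)$ where $\psi>0$, we have $h(u^*)\ge h(\bar u)$. Hence $\Phi\le\bar\Phi$ on this interval, and $\psi(y)\ge\psi(0)$. By continuity, $\psi\ge\psi(0)$ on $[0,\infty)$. Then $u^*\ge\psi(0)>0$ everywhere, which is impossible. Thus $F\ge\bar F$.

Let now $d\ge3$, $h=0$ and $g(s)=\beta s$. The minimizer $u$ of $\cp_\beta(K)$ takes values in $[0,1]$, by truncation. It is harmonic and belongs to $L^{2d/(d-2)}(\Omega)$, so it tends to zero at infinity and is a stationary state. Testing its equation with $u$ itself, we get $F=\cp_\beta(K)$. The radial stationary state is a multiple of $|x|^{2-d}$, and its flux satisfies $1/\bar F=1/(\beta P)+1/\cp(B)$. Taking $\lambda=\Lambda(K)$, we obtain \eqref{e:capacity}. If $\cp_\beta(K)=\cp_\beta(B)$, then $\Lambda(K)=1$ and $K$ is a ball.
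\end{proof}

\appendix
\section{An example with a concave transfer law}\label{s:example}
Here we take $d=3$, $h=0$ and the Michaelis-Menten law
$$g_n(s)=\frac{ns}{1+ns},$$
which satisfies all our assumptions except convexity. As $g_n$ is increasing, every body has a stationary state, obtained by minimizing a convex functional, and this state is unique by the maximum principle. We denote its flux by $F_n(K)$.

\begin{prop}
Let $B\subset\R^3$ be the closed unit ball. There is a smooth convex body $K$ with $|K|=|B|$ such that $F_n(K)<F_n(B)$ for all large $n$.
\end{prop}
\begin{proof}
The stationary state of the ball is $c_n/|x|$, where $c_n=g_n(1-c_n)$. Thus $c_n\to1$ and $F_n(B)=4\pi c_n\to4\pi$. It is enough to find $K$ with $\sup_nF_n(K)<4\pi$.

For $\theta\in\partial B$, let $Y(\theta)=3\theta_3^2-1$. This is a spherical harmonic of degree two, with $\int_{\partial B}Y^2\,d\HH^2=16\pi/5$. For small $\eps>0$ we set
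$$K=\big\{r\theta\ :\ \theta\in\partial B,\ 0\le r^3\le1+3\eps Y(\theta)\big\}\qquad\text{and}\qquad\zeta(r\theta)=\frac1{2r}-\frac{Y(\theta)}{20r^3}.$$
Then $K$ is smooth and convex, $|K|=|B|$, and $\zeta$ is harmonic away from the origin. On $\partial B$ we have $\zeta<1$ and $\partial_r\zeta<0$. So, for small $\eps$, we have $\zeta\le1$ and $\partial_\nu\zeta\ge0$ on $\partial K$.

Let $u$ be the stationary state of $K$. By Green's identity and the bound $u\le1$,
$$\int_{\partial K}\zeta\,g_n(1-u)\,d\HH^2=\int_{\partial K}u\,\partial_\nu\zeta\,d\HH^2\le\int_{\partial K}\partial_\nu\zeta\,d\HH^2=2\pi.$$
Since $g_n\le1$, we deduce that
$$F_n(K)\le2\pi+\int_{\partial K}(1-\zeta)\,d\HH^2.$$
Up to terms of order $\eps^2$, the area element of $\partial K$ is $1+2\eps Y$, and on $\partial K$ we have $\zeta=\frac12(1-\eps Y)-\frac1{20}Y(1-3\eps Y)$. As $Y$ has mean zero,
$$\HH^2(\partial K)=4\pi+O(\eps^2)\qquad\text{and}\qquad\int_{\partial K}\zeta\,d\HH^2=2\pi+\frac{\eps}{20}\cdot\frac{16\pi}5+O(\eps^2).$$
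Therefore $F_n(K)\le4\pi-\frac{4\pi}{25}\eps+O(\eps^2)$, uniformly in $n$, and we conclude by fixing $\eps$ small.
\end{proof}

\end{document}
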